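\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\XX}{\mathbb{X}}\newcommand{\TT}{\mathbb{T}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\fd}{\mathfrak{d}}\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
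\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Frac}{Frac}\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Morphisms onto non-toric manifolds]{Boundedness of finite morphisms onto non-toric manifolds of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective manifold of Fano type and of dimension $n$, with an ample divisor $H$. We prove that $X$ is non-toric if and only if there is an integer $m$ such that $f^*H-m(K_Y+(n+2)L)$ is not nef for any finite morphism $f:Y\to X$ from a projective manifold and any very ample $L$ on $Y$. Nothing is assumed about the Picard numbers or about the geometry of $Y$. Amerik's boundedness conjecture follows as the case of Picard number 1. The case $Y=X$ shows that rationally connected manifolds with an int-amplified endomorphism are toric.
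\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
All varieties are defined over $\CC$, and finite morphisms $Y\to X$ are understood to be surjective. A toric variety has endomorphisms which multiply every divisor class by an arbitrarily large integer. Two well-known problems predict that this behaviour is exceptional.

\begin{conjecture}[{\cite[Conjecture B]{Ame97}}]\label{conj}
Let $X\not\cong\PP^n$ and $Y$ be projective manifolds of dimension $n\ge2$ with $b_2=1$. Then the degree of a finite morphism $Y\to X$ has an upper bound depending only on discrete invariants of $X$ and $Y$.
\end{conjecture}

\begin{question}[{\cite[Question 4.4]{Fak03}, \cite[Question 1.2]{MZg23}}]\label{ques}
Suppose that a rationally connected projective manifold has an endomorphism $f$ which is \emph{int-amplified}, i.e., $f^*H-H$ is ample for some ample $H$. Must the manifold be toric?
\end{question}

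Conjecture \ref{conj} holds if $X$ is not Fano (\cite{KO75}, \cite[Proposition 2.1]{ARV99}), if $n\le3$ (\cite{Ame97}, \cite{ARV99}), or if $X$ is a quadric (\cite{Ame07}). For Fano $Y$, the degree was bounded by Hwang and Mok when $X$ has a rational curve with trivial normal bundle (\cite{HM03}), and by Shao and Zhong when $X$ is a fourfold of index $>1$ (\cite{SZ22}). Kawakami and Totaro strengthened the latter result by means of Bott vanishing (\cite{KT23}). Among the known cases of Question \ref{ques} are surfaces (\cite{Nak02}), Fano threefolds (\cite{MZZ22}), Fano manifolds of large index (\cite{SZ22}) and Galois endomorphisms (\cite{JL26}).

The two problems are treated side by side in \cite{SZ22}. The first restricts the Picard number, while the second supplies a map that can be iterated. We show that neither feature is needed. Recall that $X$ is \emph{of Fano type} if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample for some $\QQ$-divisor $\Delta\ge0$. Our main result is the following.

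\begin{theorem}\label{main}
Let $X$ be a projective manifold of Fano type and of dimension $n$, and $H$ an ample divisor on $X$. Then $X$ is toric if and only if the following condition holds.
\begin{itemize}
\item[$(*)$] For every $m\ge1$ there are a projective manifold $Y_m$, a very ample divisor $L_m$ on it and a finite morphism $f_m:Y_m\to X$ such that
\[f_m^*H-m\,(K_{Y_m}+(n+2)L_m)\ \text{ is nef.}\]
\end{itemize}
\end{theorem}

In particular, if $X$ is not toric and $Y$ is any fixed projective manifold, the pullbacks $f^*H$ cannot become arbitrarily ample. For Fano manifolds the bound is uniform.

\begin{corollary}\label{cor-fano}
For each $n$ there is an integer $m(n)$ with the following property. Let $f:Y\to X$ be a finite morphism from a projective manifold onto a non-toric Fano manifold of dimension $n$, and let $L$ be very ample on $Y$. Then $-f^*K_X-m(n)(K_Y+(n+2)L)$ is not nef. If $\rho(Y)=1$, this gives
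\[\deg(f)\,(-K_X)^n<m(n)^n\,(K_Y+(n+2)L)^n .\]
Hence Conjecture \ref{conj} holds.
\end{corollary}

\begin{corollary}\label{cor-endo}
Question \ref{ques} has a positive answer. In particular, $\PP^n$ is the only Fano manifold of Picard number $1$ with a surjective endomorphism of degree $>1$.
\end{corollary}

Under $(*)$ there is no dynamical system, so neither the equivariant minimal model program nor totally invariant subvarieties (cf.~\cite{LM26}, \cite{MY26}) are available. We use instead the valuations along which the $f_m$ become totally ramified as $m\to\infty$. The core of the paper is Theorem \ref{thm-val}, which shows that such valuations come from torus actions. It implies that the Cox ring of $X$ is a tensor product of singly graded rings (Proposition \ref{prop-tensor}). Minimal rational curves then show that each factor is a polynomial ring.

Several ideas are borrowed. The trace of differential forms is used as in \cite{KT23}. Lemma \ref{lem-nonfree} develops the use of curves with a negative normal direction in \cite{Ame97} and \cite[Section 8]{SZ22}. The passage from semipositivity to the linearity of minimal rational tangents in Section \ref{sec-proof} is the argument of Fang and Sun \cite[Proposition 4.4]{FS26}, who obtain the semipositivity from a hypothesis on Frobenius pullbacks of $T_X$.

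Our proof uses the Fano type hypothesis to know that the Cox ring is finitely generated and klt. It leaves the following open.

\begin{question}
Is every rationally connected projective manifold satisfying $(*)$ of Fano type?
\end{question}

\section{Preliminary}
Until the end of Section \ref{sec-proof}, $X$ is a projective manifold of Fano type satisfying $(*)$. We often drop the index $m$ from $f_m$, $Y_m$ and $L_m$.

\begin{notation}
\leavevmode
\begin{itemize}
\item $X$ is rationally connected (\cite{Zha06}). So it is simply connected and $H^1(X,\cO_X)=0$.
\item $R=\bigoplus_{d\in\Pic X}R_d$ is the Cox ring, $\XX=\Spec R$ and $N=\dim\XX$. The ring $R$ is finitely generated and factorial (\cite{BCHM10}, \cite{ADHL15}), and $\XX$ is klt (\cite{GOST15}).
\item $T$ is the torus with character group $\Pic X$, and $\widehat X\subseteq\XX$ is the universal $T$-torsor over $X$. It is simply connected, and its complement has codimension $\ge2$. We fix a generator $\mathrm{vol}$ of $\omega_\XX$.
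\item For a morphism $\varphi:Z\to X$ with $Z$ smooth, $\cE_Z$ is the bundle of $T$-invariant vector fields on $\varphi^*\widehat X$. It is an extension of $T_Z$ by a trivial bundle, and its sections differentiate the sections of each $\varphi^*\cO_X(d)$.
\item The \emph{log order} of a rational top form along $c\cdot\ord_E$ is $c(1+\ord_E)$. It is unchanged by pulling back to a finite extension and extending the valuation.
\item A \emph{valuation} of $R$ is a $T$-invariant valuation $v$ of $\Frac R$ which is trivial or a positive rational multiple of a divisorial one. On $R_d$ it has the form $v(r)=v_X(\dv r)+\ell(d)$, where $v_X=v|_{\CC(X)}$ and $\ell$ is linear. The log order of $\mathrm{vol}$ along $v$ is $A(v)=A_X(v_X)+\ell(-K_X)$, where $A_X$ is the log discrepancy. We write $v'\ge v$ if this inequality holds on $R$.
\item Fix a K\"ahler form $\theta$ on a projective manifold $B$. A torsion-free sheaf is \emph{$\delta$-positive} if it has a singular Hermitian metric with curvature $\ge-\delta\theta$ in the sense of \cite{HPS18}. We call it \emph{pseudo-effective} if this holds for all $\delta>0$. Both notions pass to direct sums, determinants and targets of generically surjective maps.
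\item For a torsion-free sheaf $\cF$, the saturated sum of its $\delta$-positive subsheaves is independent of $\delta$ for small $\delta$. It is the largest pseudo-effective subsheaf of $\cF$, denoted by $\cF^+$.
\end{itemize}
\end{notation}

We shall use the following known results.

\begin{theorem}\label{known}
Let $g:V\to B$ be a surjective morphism of projective manifolds.
\begin{enumerate}
\item \textup{(\cite{HPS18})} If a line bundle $\mathcal M$ on $V$ has a singular metric with trivial multiplier ideal and curvature $\ge-\delta g^*\theta$, then $g_*(\omega_{V/B}\otimes\mathcal M)$ is $\delta$-positive.
\item \textup{(\cite[Theorem 4.13]{Cam04}, \cite[Theorem 1.1]{Fuj14})} For a reduced snc divisor $D$ on $V$, the sheaf $g_*\omega_{V/B}(D)$ is weakly positive.
\item \textup{(\cite[Theorem 1.2]{HIM19}, \cite[Theorem 1.18]{DPS94})} A pseudo-effective reflexive sheaf on $X$ with $c_1=0$ is a numerically flat vector bundle, and hence trivial.
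\item \textup{(\cite{Xu14}; see \cite[Section 3]{Zhu23})} The log canonical threshold of an ideal cosupported at the vertex of $\XX$ is computed by a \emph{Koll\'ar component}. This is the unique exceptional divisor $E$ of a projective modification $\XX'\to\XX$ of the vertex such that $(\XX',E)$ is plt and $-E$ is ample.
\end{enumerate}
\end{theorem}

Put $P=K_Y+(n+2)L$ and $\epsilon_m=(N+n+3)/m$. The divisor $P$ is very ample, $P-L$ is nef and $H^1(Y,P)=0$. As $T_Y(K_Y+nL)=\Omega_Y^{n-1}(nL)$ is globally generated, so is $\cE_Y(P)$. Since $-K_Y=(n+1)P-(n+2)(P-L)$, condition $(*)$ shows that
\begin{equation}\label{small}
\epsilon_mf^*H-D\ \text{ is ample for }D=P,\ \ D=K_Y\ \text{ and }\ D=(N+1)P-K_Y.
\end{equation}

Let $y$ be a section of $f^*\cO_X(d)(D)$, where $D$ is $P$ or $K_Y$. Take a sufficiently divisible $q$, and let $y'$ run through a basis of the sections of $q(\epsilon_mf^*H-D)$. The characteristic polynomial of $y^qy'$ over $X$ has coefficients $c_i\in R_{iq(d+\epsilon_mH)}$. We attach to $y$ the finite set $\mathfrak c$ of all the symbols $c_i^{1/iq}$, and put $v(\mathfrak c)=\min v(c_i)/iq$. By the Newton polygon,
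\[v(\mathfrak c)=\min_w w(\dv y)+\ell(d+\epsilon_mH),\]
where $w$ runs through the extensions of $v_X$ to $\CC(Y)$.

Let $\fj_m$ be the set attached to the Jacobian of $f_m$. For $r\in R_d$, let $\fd_m(r)$ be the union of the sets attached to $\partial r$, with $\partial$ in a basis of $H^0(Y,\cE_Y(P))$. The ramification formula gives
\begin{equation}\label{jac}
A(v)-v(\fj_m)=\max_wA_Y(w)-\epsilon_m\ell(H),\qquad\text{so}\quad\limsup_m v(\fj_m)\le A(v).
\end{equation}
We say that $v$ is \emph{totally ramified} if $\max_wA_Y(w)\to0$, that is, if $v(\fj_m)\to A(v)$. For a prime divisor on $X$, this means that all the ramification indices over it tend to infinity. We say that a $T$-homogeneous $r\ne0$ is \emph{$v$-stable} if $\liminf_m v(\fd_m(r))\ge v(r)$.

\begin{lemma}\label{lem-basic}
Let $v$ and $v'$ be valuations of $R$.
\begin{enumerate}
\item If $v$ is totally ramified, then every $T$-homogeneous $r\ne0$ is $v$-stable.
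\item Suppose that $\dlog g_1\wedge\dots\wedge\dlog g_N$ has log order zero along $v$ for some Laurent monomials $g_j$ in $v$-stable elements. Then $v$ is totally ramified.
\item Suppose that $v$ is totally ramified and $v'\ge v$. Then $A(v')\ge A(v)$, and $v'$ is totally ramified if equality holds. Every $T$-homogeneous $r\neq0$ with $v'(r)=v(r)$ is $v'$-stable.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w=c\cdot\ord_E$ on a model $Y'$ of $Y$. The determinant of $T_{Y'}(-\log E)\to T_Y$ has $w$-order $A_Y(w)$. So $w(\partial g/g)\ge-A_Y(w)$ for every rational function $g$ and every vector field $\partial$ regular at the centre of $w$. This gives (1).

For (2), evaluate the form on a local frame $\partial_1,\dots,\partial_N$ of $\cE_Y$. We get $A_Y(w)=-w(\det(\partial_ig_j/g_j))\le o(1)$.

Part (3) follows from $v'(\fj_m)\ge v(\fj_m)$ and $v'(\fd_m(r))\ge v(\fd_m(r))$, together with \eqref{jac} and (1).
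\end{proof}

\begin{lemma}\label{lem-fg}
If $v$ is totally ramified with integer values, then $\bigoplus_{j\in\ZZ}\{r\in R: v(r)\ge j\}$ is a finitely generated algebra.
\end{lemma}

\begin{proof}
Let $\Delta_m$ be the direct image of the ramification divisor of $f_m$, divided by $\deg f_m$. The log discrepancy of $(X,\Delta_m)$ at a valuation is an average of the numbers $A_Y(w)$, so this pair is klt. By \eqref{small}, $\epsilon_mH-(K_X+\Delta_m)$ is ample.

Take a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. For small $a>0$ and $m\gg0$, the pair $(X,(1-a)\Delta_m+a\Delta)$ is klt and log Fano. The divisor defining $v_X$, if there is one, has log discrepancy $<1$ for this pair. By \cite[Corollary 1.4.3]{BCHM10}, it lies on a $\QQ$-factorial model $X'\to X$ of Fano type. Our algebra is a multi-section ring on $X'$, so it is finitely generated by \cite[Corollary 1.3.2]{BCHM10}.
\end{proof}

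Let $\TT\supseteq T$ be a torus acting faithfully on $R$, with character lattice $M$. Let $\kappa\in M$ be the weight of $\mathrm{vol}$. For a $\TT$-invariant valuation $v$ and $\mu\in M^\vee_\QQ$, define the valuation
\[(v+\mu)\Big(\sum r_\chi\Big)=\min_\chi\,(v(r_\chi)+\mu(\chi)),\]
where $r_\chi$ has weight $\chi$. Then $A(v+\mu)=A(v)+\mu(\kappa)$. Taking $v$ trivial, we regard $\mu$ itself as a valuation.

We have $(v+\mu)(\fj_m)\ge v(\fj_m)+\mu(\fj_m)$. Hence $v+\mu$ is totally ramified when $v$ and $\mu$ are. So the totally ramified elements of $M_\QQ^\vee$ form a convex cone $\Lambda$, which contains all the cocharacters of $T$.

\begin{notation}\label{not-T}
From now on, $\TT$ has maximal dimension among the tori for which $\Lambda$ spans $M^\vee_\QQ$. (The torus $T$ is one of these.) Consequently, if a totally ramified valuation comes from a torus action commuting with $\TT$, then it lies in $M^\vee_\QQ$. We denote by $\sigma\subseteq M_\QQ$ the weight cone of $R$, which is strictly convex.
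\end{notation}

\section{A vanishing theorem and two applications}
The main result of this section transfers vanishing theorems from the $Y_m$ to varieties mapping to $X$.

Let $Z$ be a smooth variety, $\varphi:Z\to X$ a morphism, and $\pi:Z\to B$ a projective morphism onto a variety which is either affine, or smooth and projective. Let $\Theta$ be a $\QQ$-divisor with snc support $\Sigma$, none of whose coefficients on $\Sigma$ is an integer. Assume that $-\Theta+\pi^*\Psi$ is ample for a $\QQ$-Cartier divisor $\Psi$ on $B$. Put
\[\cI=\omega_Z\otimes\cE_Z(-\log\Sigma)(-\lfloor\Theta\rfloor).\]
Let $h:Z'\to Z$ be a resolution of a dominant component of $Z\times_XY$ such that $h^{-1}(\Sigma)$ is snc, and let $\varphi':Z'\to Y$ be the projection. Put
\begin{equation}\label{defA}
\cA=h_*\big(\omega_{Z'}\otimes\varphi'^*\cE_Y(-\lfloor h^*\Theta\rfloor)\big).
\end{equation}
The map $df$ and the trace of top forms, divided by $\deg h$, define a homomorphism $\tr$ from $\cA$ to the rational sections of $\omega_Z\otimes\varphi^*\cE_X$.

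\begin{proposition}\label{prop-van}
For $m\gg0$ the following hold.
\begin{enumerate}
\item $R^1\pi_*\cA=0$. If $B$ is smooth and projective and $\Psi$ has class $\delta\theta$, then $\pi_*\cA\otimes\omega_B^{-1}$ is $\delta$-positive.
\item Pullback gives a homomorphism $\cI\to\cA$, whose composite with $\tr$ is induced by $d\varphi$.
\item Use a rational section of $\varphi^*\widehat X$ to regard elements of $R$ as rational functions on $Z$. Let $G\subseteq Z$ be a prime divisor, $\xi$ a section of $\cA$ at its generic point, and $r\in R_d$. Then the form $(\tr\xi)(r)$ has log order along $G$ strictly greater than
\[\ord_G\Theta+\ord_G\fd_m(r)-c_G\,\epsilon_m .\]
The constant $c_G$ is independent of $m$, and is zero if the chosen section is regular at the generic point of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $p:V=\PP(\varphi'^*\cE_Y(P))\to Z'$, and put $D=(N+1)P-K_Y$. Then $p_*\omega_{V/Z'}(N+1)=\varphi'^*\cE_Y(D)$. Hence $\cA=(hp)_*(\omega_V\otimes\mathcal M)$, where, omitting pullbacks to $V$,
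\[\mathcal M+\Psi\equiv\{h^*\Theta\}+\cO_V(N+1)+(\epsilon_mf^*H-D)+(-\Theta+\Psi-\epsilon_m\varphi^*H).\]
The last bracket is ample on $Z$ for $m\gg0$. The bundle $\cO_V(1)$ is nef and $p$-ample. By \eqref{small}, the right-hand side is a klt snc boundary plus a nef and big divisor. Now apply the relative Kawamata--Viehweg vanishing theorem and Theorem \ref{known}(1).

(2) Locally, $\omega_Z\otimes\cE_Z$ is a direct sum of $\Omega_Z^{\dim Z-1}$ and copies of $\omega_Z$. Under this identification, $\cI$ consists of logarithmic forms twisted by $-\lceil\Theta\rceil$. Logarithmic forms pull back to logarithmic forms, and $h^*\lceil\Theta\rceil\ge\lfloor h^*\Theta\rfloor+h^{-1}(\Sigma)$. So $\cI$ pulls back into $\omega_{Z'}\otimes\cE_{Z'}(-\lfloor h^*\Theta\rfloor)$, and we compose with $d\varphi'$. The last assertion is the chain rule.

(3) Assume first that the section is regular along $G$. Let $G'\subseteq Z'$ dominate $G$ with ramification index $e$. The characteristic polynomials give $\ord_{G'}(\partial r)\ge e\ord_G\fd_m(r)$ for local sections $\partial$ of $\cE_Y$. So $\xi(r)$ has log order $>e(\ord_G\Theta+\ord_G\fd_m(r))$ along each such $G'$, and taking the trace gives the claim. A change of section affects $r$ and $\fd_m(r)$ according to their degrees, which differ by $\epsilon_mH$.
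\end{proof}

\begin{lemma}\label{lem-nonfree}
If a prime divisor $D\subseteq X$ is covered by non-free rational curves, then $\ord_D$ is totally ramified.
\end{lemma}

\begin{proof}
Let $C=\PP^1\to D$ be a very general member of a dominating family of such curves. Then $T_X|_C=\mathcal N\oplus\cL$, where $\mathcal N$ is nef and generically equal to $T_D$, and $\cL$ is a negative line bundle.

We have $H^1(C,T_X|_C\otimes\cL^{-j})=0$ for all $j\ge1$. Hence $C\to X$ extends to the formal completion of the total space of $\cL$ along $C$, with normal derivative $\cL\subseteq T_X|_C$. Contract $C$ to a point and apply Artin approximation \cite{Art69} there. We obtain a smooth surface $Z\supseteq C$, a projective birational morphism to an affine surface which contracts only $C$, and a morphism $\varphi:Z\to X$ inducing $N_{C/Z}\cong\cL$.

Fix a rational $0<t<1$ and apply Proposition \ref{prop-van} with $\Theta=tC$. Consider
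\[\cA\to\omega_Z\otimes\varphi^*\cE_X\to\omega_Z|_C\otimes\cL=\omega_C .\]
If this map were nonzero, it would be surjective on $H^1$, because coherent sheaves on $Z$ have no $H^2$. Thus it is zero for $m\gg0$.

Suppose that a component of $f^{-1}(D)$ has ramification index $e<1/t$. At a general point of $C$, the surface $Z$ is transversal to $D$. So for a suitable $Z'$ the map $h$ is locally $(x_1,x_2)=(y_1^e,y_2)$, and $\lfloor h^*\Theta\rfloor=0$ there. The section $dy_1\wedge dy_2\otimes\partial_{y_1}$ maps to a nonzero multiple of $dx_1\wedge dx_2\otimes\partial_{x_1}$, which survives in $\omega_C$. This is a contradiction, so all the indices are $\ge1/t$ for $m\gg0$.
\end{proof}

\begin{lemma}\label{lem-euler}
Let $E$ be a $\TT$-invariant Koll\'ar component such that $\ord_E$ is totally ramified. Then $\ord_E\in M_\QQ^\vee$.
\end{lemma}

\begin{proof}
Take a log resolution $\nu:Z\to\XX'$ which resolves $\XX\dashrightarrow X$. We may assume that the exceptional locus $\Sigma$ of $Z\to\XX$ is an snc divisor containing the preimage of $\XX\setminus\widehat X$. Write $A_G$ for the log discrepancy of a divisor $G$ over $\XX$.

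As $(\XX',E)$ is plt, $A_G>A_E\ord_G\nu^*E$ for $G\ne E$. So a small perturbation $\Theta$ of $A_E\,\nu^*E$, with support $\Sigma$, satisfies
\[-\Theta\text{ is ample},\qquad A_E<\ord_E\Theta<A_E+1,\qquad\ord_G\Theta<A_G\quad(G\ne E).\]
Then $\mathrm{vol}\otimes T_Z(-\log\Sigma)(-E)\subseteq\cI$.

The bundle $T_Z(-\log\Sigma)|_E$ has a canonical section, namely $x\partial_x$ for a local equation $x$ of $E$. Lift it locally to sections $\xi_i$ of $T_Z(-\log\Sigma)$. Since $H^1(Z,\cA)=0$, there are local sections $a_i$ of $\cA$ such that the fields $\xi_i-(\tr a_i)/\mathrm{vol}$ glue to a rational vector field $\xi$ on $\XX$. By Proposition \ref{prop-van}(3), $\xi$ is regular in codimension one, so it is a derivation of $R$.

Let $r$ run through finitely many homogeneous elements generating the algebra of Lemma \ref{lem-fg}. For $m\gg0$, the same estimate and Lemma \ref{lem-basic}(1) give $\ord_E((\tr a_i)(r)/\mathrm{vol})>\ord_E(r)$. By the Leibniz rule,
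\[\ord_E\big(\xi(r)-\ord_E(r)\,r\big)>\ord_E(r)\qquad\text{for all }0\ne r\in R.\]
The $\TT$-invariant part of $\xi$ has the same property. On each finite-dimensional weight space, it acts by $j$ on the $j$-th graded piece of the filtration by $\ord_E$. Hence it is diagonalizable. Its eigenspaces form a grading of $R$ which commutes with $\TT$ and induces $\ord_E$. We conclude by Notation \ref{not-T}.
\end{proof}

\section{Positivity along rational curves}
In this section we show that tangent directions of rational curves are semipositive, in a $\TT$-equivariant sense. The main result is Proposition \ref{prop-pos}.

A $\TT$-invariant valuation $u$ with value group $\ZZ$ is \emph{admissible} if $u\le0$ on $R\setminus\{0\}$ and $v=u+\lambda$ is totally ramified for some $\lambda\in M_\QQ^\vee$. Adding an element of $\Lambda$, we may take $\lambda$ integral. By Lemma \ref{lem-fg}, the ring
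\[\cR=\bigoplus_{j\ge0}\{r\in R:u(r)\ge-j\}\,t^j\]
is then finitely generated, and we may also take $v\ge0$. Let $R_u$ be the degree zero part of $\cR$, and let $\psi:\XX\to\XX_u=\Spec R_u$ be the induced map.

For example, let $\tau$ be a proper face of $\sigma$, cut out by a primitive $\alpha\in\sigma^\vee$. Then $-\alpha$ is admissible, and we write $R_\tau$ and $\XX_\tau$ for $R_{-\alpha}$ and $\XX_{-\alpha}$.

\begin{lemma}\label{lem-fib}
Let $u$ be admissible. Every factor in $R$ of a nonzero element of $R_u$ lies in $R_u$. The map $\psi$ is smooth in codimension one, and its general fibre is irreducible and birational to a rationally connected variety.
\end{lemma}

\begin{proof}
The first assertion holds because $u\le0$. It implies that $R_u$ is factorial and that $\Frac R_u$ is algebraically closed in $\Frac R$. It also implies that a prime divisor of $\XX$ either dominates $\XX_u$ or is the pullback of a prime divisor. This gives smoothness and irreducibility.

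The form $t^{-A(u)}\mathrm{vol}\wedge\dlog t$ generates the log canonical sheaf of $(\Spec\cR,\dv t)$. Let $u'$ be a $(\TT\times\mathbb G_m)$-invariant divisorial valuation centred on $\Spec\cR$, and put $a=u'(t)$. Then $u'|_R\ge au$. The log discrepancy of $u'$ is $A(u'|_R)-aA(u)$, which is $\ge0$ by Lemma \ref{lem-basic}(3) applied to $av$. So the pair is lc.

Since $\cR[1/t]=R[t^{\pm1}]$ is klt, it follows that $\Spec\cR$ is klt. A general fibre of $\Proj\cR\to\XX_u$ is thus the $\Proj$ of a klt graded ring. Hence it is of Fano type and rationally connected. It contains the fibre of $\psi$ as the open set $t\ne0$.
\end{proof}

A \emph{$\TT$-map} $\gamma$ from a projective manifold $B$ is an equivariant morphism from a $\TT$-torsor over $B$ to $\XX$. Equivalently, it is a graded homomorphism $R\to\bigoplus_\chi H^0(B,\cL_\chi)$, where the line bundles $\cL_\chi$ depend additively on $\chi\in M$. We call $\gamma$ \emph{very general} if its image contains a very general point of $\XX$. Let $\mathcal T_\gamma$ be the sheaf of weight zero derivations $R\to\bigoplus\cL_\chi$ along $\gamma$.

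Trivialize the torsor at the generic point of $B$. Let $k$ be a finite extension of $\CC(B)$, and let $s$ be a coordinate on $\PP^1_k$. A \emph{$u$-curve through $\gamma$} consists of an effective divisor $D$ on $\PP^1_k$, supported on $k$-points other than $0$ and $\infty$, and a homomorphism $c:R\to k(s)$ such that
\[c(r)\in H^0(\PP^1_k,-u(r)D),\qquad c(r)|_{s=0}=\gamma(r).\]
Its velocity $c'(0)$ lies in $\mathcal T_\gamma\otimes k$. A derivation $\xi:R\to k(s)\,ds$ along $c$ is \emph{tame} if it satisfies two conditions:
\begin{itemize}
\item outside $D$, the forms $\xi(r)$ have at most a simple pole at $0$ and no other pole;
\item for each $x\in D$ there is $a_x\in k$ such that, for all $r$, the pole of $\xi(r)-a_x\,dc(r)$ at $x$ is bounded by $-u(r)D$.
\end{itemize}

\begin{proposition}\label{prop-pos}
Let $u$ be admissible, $\gamma$ a very general $\TT$-map from $B$, and $c$ a $u$-curve through $\gamma$. Let $\cF\subseteq\mathcal T_\gamma$ be a saturated subsheaf such that $\cF\otimes k$ contains the residue at $0$ of every tame derivation. Let $b:B'\to B$ be a smooth projective model of $k$. Then for some $l$ there is a homomorphism
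\[(b_*\omega_{B'/B})^{\oplus l}\to\cF/\cF^+\]
whose image, tensored with $k$, contains the class of $c'(0)$.
\end{proposition}

\begin{proof}
We call a divisor horizontal if it dominates $B$, and vertical otherwise.

\smallskip\noindent\emph{Step 1: a model.}
Let $x_1,\dots,x_l$ be the points of $D$ together with the points which $c$ maps outside $\widehat X$. We may assume that they are $k$-rational. Indeed, the construction below is compatible with finite extensions of $k$, and only the finite extensions themselves are used later; so we allow $k$ to be enlarged in the statement.

Regard $s$ as a rational fibre coordinate on $\cO_{B'}(-\Gamma)$ for a large effective divisor $\Gamma$. Let $S\to B'$ be the associated $\PP^1$-bundle and $S_0$ its zero section. Since $\cR$ is finitely generated and $\gamma$ is regular, we can choose $\Gamma$ so that no $c(r)$ has a vertical pole, and so that the closures $G_j$ of the $x_j$ miss $S_0$. The $G_j$ are then sections of $S\to B'$. We keep the name $D$ for its closure.

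Write $v=u+\lambda\ge0$ as above. For $r$ of weight $\chi$, $c(r)$ is a section of $\cL_\chi(\lambda(\chi)D)$ vanishing on $v(r)D$. This defines a $\TT$-torsor $\mathcal P\to S$ with an equivariant map to $\XX$.

An open subset of $X$ is equivariantly isomorphic to $(\TT/T)\times Q^\circ$. Let $W$ be a smooth projective toric variety for $\TT/T$ with a sufficiently fine fan. After shrinking $Q^\circ$, the map $W\times Q^\circ\to X$ is a morphism. Moreover, some maximal cone of $W$ is generated by the classes of integral elements $\mu_i\in\Lambda$.

Put $Z_1=\mathcal P\times^\TT W$. Let $\Xi$ be its toric boundary, and $\Xi_i$ the component belonging to $\mu_i$. The $\Xi_i$ meet in a section $S^\flat\cong S$. In generic toric fibre coordinates $z_i$, the map $Z_1\dashrightarrow X$ is given by $r\mapsto z^\chi c(r)$, where $z^\chi=\prod z_i^{\mu_i(\chi)}$. We use the same letter for a divisor on $S$ and for its preimage or strict transform.

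Resolve this map equivariantly to get $\varphi:Z\to X$, and let $\pi:Z\to B$ be the projection. Choose an invariant snc divisor $\Sigma$ on $Z$ containing $S_0$, $\Xi$, the $G_j$, the exceptional locus, and the locus where $\mathcal P$ leaves $\widehat X$. We may assume that its other components are vertical and that the $G_j$ are disjoint on $Z$. By equivariance, every horizontal exceptional divisor lies over $\Xi$.

The divisor $S_0$ is ample over $B'$, and $\Xi$ supports a divisor with positive coefficients which is ample over $S$. After adding vertical components to $\Sigma$ (and blowing up further), we therefore find a $\QQ$-divisor $\Theta_0$ with support $\Sigma$ and an ample $H_B$ on $B$ such that $-\Theta_0+\pi^*H_B$ is ample. We can arrange that the coefficients of $\Theta_0$ are
\begin{itemize}
\item negative on $S_0$ and on the horizontal divisors over $\Xi$, and
\item positive on the other non-exceptional components of $\Sigma$.
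\end{itemize}
Apply Proposition \ref{prop-van} to $\Theta=\delta\Theta_0$ and $\Psi=\delta H_B$, with $\delta$ small and $m\gg0$.

We choose the resolutions as follows near $S_0$. Take a resolution of the main component of $(W\times Q^\circ)\times_XY_m$ on which the preimage of the toric boundary is snc. Over a dense open subset of $Q^\circ$ it is smooth, with relatively snc boundary. As $\gamma$ is very general, the generic point of $S_0\subseteq S$ maps into this subset for every $m$. Over a neighbourhood of that point, we take $Z=Z_1$, and we take $Z'$ to be a component of the pullback of this resolution. There $h^*S_0$ is reduced and has no component in common with $h^*\Xi$.

\smallskip\noindent\emph{Step 2: enlarging $\cA$.}
Let $\dlog z=\bigwedge\dlog z_i$. For a rational top form $\beta$ on $B'$, put
\[\eta_\beta=(\beta\wedge\dlog s\wedge\dlog z)\otimes\partial_s .\]
Over the generic point of $B$ and away from $S_0$, this is a section of $\cI(\sum G_j)$. Its polar part along $G_j$ is a $k$-multiple of $(\beta\wedge\dlog z)\otimes e_j$, where $e_j$ is the restriction of $(s-x_j)\partial_s$. This $e_j$ is the sum of the normal Euler field of $G_j$ and a constant element of $\operatorname{Lie}\TT$. So it is a nonzero global section of $\cE_Z(-\log\Sigma)|_{G_j}$.

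Let $\cI^+\subseteq\cI(\sum G_j)$ consist of the sections with polar parts in
\[\mathcal Q=\bigoplus_j\omega_{G_j}(-\lfloor\Theta\rfloor)\cdot e_j,\]
and put $\cA^+=(\cA\oplus\cI^+)/\cI$. The map $\tr$ extends to $\cA^+$. By Proposition \ref{prop-van}(1), we have an exact sequence
\begin{equation}\label{ext}
0\to\pi_*\cA\to\pi_*\cA^+\to\pi_*\mathcal Q\to0 .
\end{equation}
If $\beta$ is regular, the form $\beta\wedge\dlog z$ on $G_j$ has only simple poles, and they lie on horizontal divisors over $\Xi$. This gives a map $(b_*\omega_{B'})^{\oplus l}\to\pi_*\mathcal Q$. It is generically bijective, since $\dlog z$ spans the logarithmic top forms on $W$.

By the choice of $Z'$ in Step 1, sections of $\cA$ may have a simple pole along $S_0$ over the generic point of $B$, in any direction of $\cE_Y$. So the pullback of $\eta_\beta$ lies in $\cA$ there. Hence $\eta_\beta$ defines an element of the generic stalk of $\pi_*\cA^+$.

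\smallskip\noindent\emph{Step 3: residues.}
Let $r$ have weight $\chi$, and let $\xi$ be a local section of $\cA$. Regard $z^{-\chi}(\tr\xi)(r)$ as a rational section of $\omega_{Z_1}\otimes\cL_\chi$. We claim that, along the prime divisors of $Z_1$ meeting $S^\flat$, its poles are bounded by
\[\textstyle\sum_i\Xi_i+S_0-u(r)D.\]
By the Leibniz rule, it suffices to treat finitely many $r$ giving generators of $\cR$. Use local sections of $\mathcal P$, and the lifts $\mu_i$ along $\Xi_i$, to trivialize. Since $\mu_i$ and $v$ are totally ramified, Lemma \ref{lem-basic}(1) gives
\[\ord_{\Xi_i}\fd_m(r)\ge\mu_i(\chi)-o(1),\qquad\ord_{G_j}\fd_m(r)\ge v(r)\ord_{G_j}D-o(1).\]
Along the other prime divisors, $\fd_m(r)$ has order $\ge0$. The constant $c_G$ vanishes for $G\not\subseteq\Sigma$. The coefficients of $\Theta$ lie in $(-1,0)$ on $\Xi_i$ and $S_0$, and are positive on the remaining components of $\Sigma$ under consideration. So the claim follows from Proposition \ref{prop-van}(3).

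Now let $\xi$ be a local section of $\pi_*\cA^+$. Take the iterated residue of $z^{-\chi}(\tr\xi)(r)$ along $S^\flat$. This is a derivation along $c$ with values in top forms on $S$, and it has no vertical poles. It is tame, up to a factor in $\omega_{B'}$, because the polar part of $\xi$ along each $G_j$ equals that of some $\eta_\beta$. Its residue along $S_0$ is therefore regular, and lies generically in $\omega_{B'}\otimes\cF$. For $\xi=\eta_\beta$ this residue is $\pm\beta\otimes c'(0)$.

Composing with the trace of $b$, we obtain $\pi_*\cA^+\otimes\omega_B^{-1}\to\cF$. The trace form of $k$ is non-degenerate, so the image tensored with $k$ contains $c'(0)$. The image of $\pi_*\cA\otimes\omega_B^{-1}$ is $\delta$-positive, so it lies in $\cF^+$. The proposition now follows from \eqref{ext}.
\end{proof}

As noted in Step 1, Proposition \ref{prop-pos} is to be read with $k$ replaced by a finite extension if necessary. This is how it is applied below.

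\begin{corollary}\label{cor-pos}
Let $u$ be admissible and $\gamma$ a very general $\TT$-map from $B$. Let $\cF\subseteq\mathcal T_\gamma$ consist of the derivations which kill $R_u$. Then $\cF/\cF^+$ is generically spanned by images of sheaves $b_*\omega_{B'/B}$, with $b$ generically finite. In particular, $\cF/\cF^+$ and $\det\cF$ are pseudo-effective.
\end{corollary}

\begin{proof}
By Lemma \ref{lem-fib}, the fibre of $\psi$ through the generic point of $\gamma$ contains rational curves through that point whose velocities span its tangent space. They are defined over finite extensions of $\CC(B)$, and each is a $u$-curve for a large $D$.

Let $\xi$ be tame and $r\in R_u$. Then $dc(r)=0$, so $\xi(r)$ has at most one pole, which is simple. Thus $\xi(r)=0$. Now apply Proposition \ref{prop-pos} and Theorem \ref{known}(1).
\end{proof}

\section{Totally ramified valuations and torus actions}
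This section is devoted to the following result.

\begin{theorem}\label{thm-val}
Every $\TT$-invariant totally ramified valuation $v$ lies in $M_\QQ^\vee$. In particular, it is trivial on the field of $\TT$-invariant rational functions.
\end{theorem}

\begin{proof}
\emph{Step 1: an admissible valuation with $A(u)=0$.}
After scaling $v$ and adding a cocharacter of $T$, we may assume that $v$ has integer values and is centred at the vertex. By Lemma \ref{lem-fg}, there is $j>0$ such that $\mathfrak a=\{v\ge j\}$ satisfies $\mathfrak a^i=\{v\ge ij\}$ for all $i$.

Let $E$ be a Koll\'ar component computing the log canonical threshold of $\mathfrak a$. It is $\TT$-invariant, being toroidal on an equivariant log resolution of $\mathfrak a$. Let $\lambda$ be the multiple of $\ord_E$ with $\lambda(\mathfrak a)=j$. Then $\lambda\ge v$ and $A(\lambda)\le A(v)$. By Lemma \ref{lem-basic}(3), $A(\lambda)=A(v)$ and $\lambda$ is totally ramified. By Lemma \ref{lem-euler}, $\lambda\in M_\QQ^\vee$.

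Put $u=v-\lambda$. We are done if $u$ is trivial. Otherwise, after scaling, $u$ is admissible and $A(u)=0$.

\smallskip\noindent\emph{Step 2: the relative tangent sheaf of $\psi$ is trivial.}
Let $U\subseteq\widehat X$ be the locus where $\psi$ is smooth, and let $\Phi$ be a general fibre of $\psi$. Dividing $\mathrm{vol}$ by a generator of $\omega_{\XX_u}$ gives a nowhere vanishing top form $\omega_\Phi$ on the smooth locus of $\Phi$.

Take an equivariant log resolution of $(\Proj\cR,\Proj\cR\setminus U)$. A boundary divisor dominating $\XX_u$ defines a $\TT$-invariant valuation $u'$ which is trivial on $R_u$. As $\cR$ is finitely generated, $u'\ge au$ for $a\gg0$. So $A(u')\ge aA(u)=0$ by Lemma \ref{lem-basic}(3). Thus $\omega_\Phi$ is a logarithmic form on $\Phi\cap U$, and its log order along every divisorial valuation is $\ge0$.

Let $\gamma$ be the $\TT$-map from $X$ induced by $\widehat X$, so that $\mathcal T_\gamma=\cE_X$. Let $\cF\subseteq\cE_X$ be as in Corollary \ref{cor-pos}. The smooth family
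\[(U\times_{\XX_u}U)/T\to U/T\]
has general fibre $\Phi\cap U$. Along the diagonal section, its relative canonical bundle is $\det\cF^\vee$. Compactify the main component to $g:V\to X$ with snc boundary, and let $D$ be the part of the boundary dominating $X$.

Restriction to the diagonal gives a map $g_*\omega_{V/X}(D)\to\det\cF^\vee$, as $X\setminus(U/T)$ has codimension $\ge2$. It is nonzero because of $\omega_\Phi$. By Theorem \ref{known}(2), $\det\cF^\vee$ is pseudo-effective.

Together with Corollary \ref{cor-pos}, this shows that $\cF^+$ and $(\cF/\cF^+)^{\vee\vee}$ are pseudo-effective with $c_1=0$. So they are trivial by Theorem \ref{known}(3). Every homomorphism $b_*\omega_{B'/X}\to\cO_X$ is a constant multiple of the trace, which is surjective. By Corollary \ref{cor-pos} again, $\cF/\cF^+$ contains all the constant sections of its double dual, so it is itself trivial. Since $H^1(X,\cO_X)=0$, the sheaf $\cF$ is trivial.

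\smallskip\noindent\emph{Step 3: the torus.}
Let $G$ be the identity component of the group of $T$-equivariant automorphisms of the $R_u$-algebra $R$. It is a linear algebraic group with Lie algebra $H^0(X,\cF)$. By Step 2, it has a dense orbit on $\Phi$.

Suppose that $G$ contains an additive group. Then $\Phi$ contains a smooth open cylinder $\Phi_0\times\mathbb A^1$, and $\omega_\Phi$ has a pole of order $\ge2$ along $\Phi_0\times\{\infty\}$. This is impossible, so $G$ is a torus. It is normalized by $\TT$, and hence commutes with $\TT$.

The generic fibre of $\psi$ thus contains the split torus $G$ as an open subset. On it, the logarithmic form $\omega_\Phi$ is a multiple of the invariant volume form. The valuation $u$ is trivial on $\Frac R_u$, and this form has log order $A(u)=0$ along it. The divisorial valuations with this property are the toric ones. So $u$ comes from a cocharacter of $G$, and $v=u+\lambda$ lies in $M_\QQ^\vee$ by Notation \ref{not-T}.
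\end{proof}

\section{Decomposition of the Cox ring, Proof of Theorem \ref{main}}\label{sec-proof}
We first establish the following decomposition.

\begin{proposition}\label{prop-tensor}
The cone $\sigma$ is simplicial, and $R=\bigotimes_\rho R_\rho$, where $\rho$ runs through its extremal rays.
\end{proposition}

We may assume that $\dim\sigma\ge2$. By \cite[Theorem 3.4 and Section 6]{AH06}, we can write
\[R=\bigoplus_{\chi\in\sigma\cap M}H^0(Q,\mathfrak D(\chi))\,x^\chi .\]
Here $Q$ is the normalized main component of the inverse limit of the GIT quotients of $\XX$ by $\TT$, and it is projective. The $\QQ$-divisors $\mathfrak D(\chi)$ are semiample, and they depend on $\chi$ in a concave piecewise linear way. Finitely many of them have an ample sum.

\begin{lemma}\label{lem-linear}
The function $\mathfrak D$ is linear. Consequently:
\begin{enumerate}
\item $R$ is finite over the subalgebra generated by the $R_\rho$;
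\item if $\tau$ is a facet of $\sigma$ and $\rho\not\subseteq\tau$ is an extremal ray, then $R_\tau$ and $R_\rho$ generate a subalgebra of dimension $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the coefficient $\mathfrak D_\Gamma$ of some prime divisor $\Gamma\subseteq Q$ is not linear. Define a $\TT$-invariant valuation by $v(hx^\chi)=\ord_\Gamma h$. Call $r\in R_\chi$ \emph{minimal} if $v(r)=-\mathfrak D_\Gamma(\chi)$. Minimal elements exist for all sufficiently divisible $\chi\in\sigma$.

Ratios of minimal elements of equal weight contain a transcendence basis of $\CC(\Gamma)$, by ampleness. By non-linearity, some ratio $r_1r_2/r_3$ of minimal elements has weight zero and nonzero order along $\Gamma$. Add minimal elements whose weights form a basis of $M_\QQ$. We get $g_1,\dots,g_N$ such that $\bigwedge\dlog g_j$ has log order zero along $v+\mu$ for every $\mu$.

Let $r\in R_\chi$ be one of the finitely many minimal elements used. By convexity of $-\mathfrak D_\Gamma$, there is $\lambda\in M^\vee_\QQ$ with $v\ge\lambda$ and $v(r)=\lambda(\chi)$. Choose $\mu$ so deep in $\Lambda$ that $\lambda+\mu\in\Lambda$ for all these $\lambda$. By Lemma \ref{lem-basic}(3), each $r$ is $(v+\mu)$-stable. By Lemma \ref{lem-basic}(2), $v+\mu$ is totally ramified. It is nontrivial on $\CC(Q)$, which contradicts Theorem \ref{thm-val}. So $\mathfrak D$ is linear.

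The variety $\Spec_Q\bigoplus\cO_Q(\mathfrak D(\chi))$ maps onto $\XX$. By linearity, it is finite over a bundle of affine toric varieties over $Q$. Suppose that all the elements of nonzero weight in all the $R_\rho$ vanish at one of its points. By semiampleness, that point lies over a vertex of this bundle, so it maps to the vertex of $\XX$. This proves (1).

For (2), take sufficiently divisible $\chi$ and $\chi'$ in the relative interiors of $\tau$ and $\rho$. Then $\chi+\chi'$ is interior to $\sigma$, so $\mathfrak D(\chi+\chi')$ is ample. The space $R_\chi R_{\chi'}$ is a free subsystem of it. Finally, $\tau$ and $\rho$ span $M_\QQ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tensor}]
Let $\tau$ be a facet, and let $U$ be the locus in $\widehat X$ where $\psi_\tau:\XX\to\XX_\tau$ is smooth. Write $\kappa_\tau$ for the weight of a generator of $\omega_{\XX_\tau}$. The relative canonical bundle on $U$ has a generator $\omega$ of weight $\zeta=\kappa-\kappa_\tau$. Since $\XX$ is klt, $\kappa$ is interior to $\sigma$. So $\zeta$ is not in the span of $\tau$.

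We claim that $\zeta\in\sigma$. Let $\alpha$ be an integral interior point of $\sigma^\vee$, and grade $R$ by $\alpha$. Take a complete intersection curve in $\Proj R$ through a very general point and inside the image of $U$. A finite cover $B$ of it carries a very general $\TT$-map with image in $U$, such that $\deg\cL_\chi=a\,\alpha(\chi)$ for some $a>0$. The sheaf $\cF$ of Corollary \ref{cor-pos} has determinant $\cL_\zeta$. So $\alpha(\zeta)\ge0$, and the claim follows.

Let $\rho\not\subseteq\tau$ be an extremal ray and $e=N-\dim\XX_\tau$. For homogeneous $r_1,\dots,r_e\in R_\rho$, write
\[dr_1\wedge\dots\wedge dr_e=p\cdot\omega\]
on the fibres of $\psi_\tau$, where $p\in R$. By Lemma \ref{lem-linear}(2), some $p$ is nonzero. The weight of a nonzero $p$ plus $\zeta$ lies in $\rho$. By extremality, $\zeta\in\rho$ and $p\in R_\rho$. In particular, $\rho$ is the only extremal ray outside $\tau$. This holds for every facet, so $\sigma$ is simplicial.

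The functions $p$ are the Pl\"ucker coordinates of the tangent spaces of the images in $\XX_\rho$ of the fibres of $\psi_\tau$. As they lie in $R_\rho$, these images are the leaves of a distribution of rank $e$ on $\XX_\rho$. If $\dim\XX_\rho>e$, we obtain a nonconstant element of $\Frac R_\rho\cap\Frac R_\tau$. Written in lowest terms, it has numerator and denominator in $R_\rho\cap R_\tau=\CC$ by Lemma \ref{lem-fib}, which is absurd.

So $\dim\XX_\rho=e$, and $\XX\to\XX_\tau\times\XX_\rho$ is finite and surjective by Lemma \ref{lem-linear}(1). Its Jacobian has weight $\kappa_\rho-\zeta$, so it lies in $R_\rho$. But primes of $R_\rho$ remain prime in $R$, so the map is unramified along them. Hence the map is \'etale in codimension one.

The smooth locus of $\XX$ is simply connected. So over the product of the smooth loci of $\XX_\tau$ and $\XX_\rho$, our map is the product of their universal covers. Both covers are trivial, since $\psi_\tau$ and $\psi_\rho$ have irreducible general fibres. Thus $R=R_\tau\otimes R_\rho$. Restricting these decompositions to the faces of $\sigma$ gives the result.
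\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is toric, its multiplication maps give $(*)$. Conversely, assume $(*)$. By \cite[Corollary 2.10]{HK00}, it suffices to show that each $\XX_\rho$ is an affine space. Suppose that one of them, $\XX_{\rho_0}$, is not. Then it is singular at its vertex $0$.

\smallskip\noindent\emph{Step 1: a quotient of Picard number $1$.}
The torus $T$ acts on $\XX_\rho$ through a character $d_\rho$ and a faithful $\mathbb G_m$-action. A point $(y_\rho)$ of $\XX=\prod\XX_\rho$ lies in $\widehat X$ if and only if $H$ lies in the cone spanned by the $d_\rho$ with $y_\rho\ne0$. As $\widehat X$ is smooth, $y_{\rho_0}\ne0$ on $\widehat X$.

Take a minimal set $I$ of rays such that $H$ is in the cone spanned by the $d_\rho$ with $\rho\in I$. Then $\rho_0\in I$, and these $d_\rho$ are linearly independent. Since $T$ acts freely on $\widehat X$, they form a basis of $\Pic X$. It follows that $\XX_{\rho_0}\setminus\{0\}$ is smooth, with a free $\mathbb G_m$-action.

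Hence $F=\Proj R_{\rho_0}$ is a projective manifold of positive dimension, with $\Pic F=\ZZ$ and Cox ring $R_{\rho_0}$. The projection $X\to F$ is a Zariski locally trivial bundle. In particular, $F$ is rationally connected, so it is Fano and simply connected. We shall show that $F$ is a projective space, which is a contradiction.

\smallskip\noindent\emph{Step 2: minimal rational curves.}
Suppose that a prime divisor of $F$ is covered by non-free rational curves. These curves lift to non-free curves covering its preimage in $X$. By Lemma \ref{lem-nonfree}, that preimage is totally ramified. It is $\TT$-invariant and its valuation is nontrivial on $\CC(F)$, contradicting Theorem \ref{thm-val}.

Let $d$ be the least degree of a free rational curve on $F$, and let $\mathcal K$ be a component of the space of rational curves containing a free curve of degree $d$. By the last paragraph, the non-free rational curves of degree $\le d$ avoid an open set $F^\circ$ whose complement has codimension $\ge2$. So no degeneration of a member of $\mathcal K$ into a reducible or non-reduced cycle meets $F^\circ$. The evaluation map of the universal family is therefore smooth and proper over $F^\circ$. Since $F^\circ$ is simply connected, its fibres $\mathcal K_x$ are irreducible.

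Put $p=\dim\mathcal K_x$. A general member $C$ of $\mathcal K$ satisfies
\[T_F|_C=T_C^+\oplus\cO^{\oplus q},\qquad T_C^+=\cO(2)\oplus\cO(1)^{\oplus p}.\]
The tangent directions of the members through a general $x$ sweep out a variety $\mathcal C_x$ of dimension $p$ (see \cite[Section IV.2]{Kol96}).

\smallskip\noindent\emph{Step 3: $\mathcal C_x$ is linear \textup{(cf.~\cite[Proposition 4.4]{FS26})}.}
We may assume that $p>0$. Let $y\in\XX$ be very general, with image $x\in F$. Let $B$ be a smooth projective curve in $\mathcal K_x$ through two general points, and let $\gamma$ be the constant $\TT$-map from $B$ with value $y$.

Let $-u$ be the grading of the factor $R_{\rho_0}$. The generic member $C$ of $B$ lifts to a $u$-curve $c$ through $\gamma$ which is constant on the other factors; its divisor $D$ is a member of $|\cO_F(1)|_C|$. A tame derivation induces a section of $\omega_C(0)\otimes T_F|_C$. As $\omega_C(0)$ has degree $-1$, the residue of this section lies in $T^+_{C,x}$.

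So Proposition \ref{prop-pos} applies to the saturated subsheaf $\cF\subseteq T_y\XX\otimes\cO_B$ which is generically the preimage of $T^+_{C,x}$. A pseudo-effective subsheaf of a trivial bundle on $B$ is a constant subbundle. Hence $\cF^+$ is constant, and $\cF/\cF^+$ has no nonzero pseudo-effective subsheaf. It follows that $c'(0)\in\cF^+\otimes k$.

Thus a fixed subspace of $T_xF$ contains the tangent directions of the general members of $B$, and is contained in their spaces $T^+_{C,x}$. So $\mathcal C_x\subseteq\PP(T_{C,x}^+)$ for general $C\in\mathcal K_x$, where $\PP$ here denotes the space of lines. Both sides have dimension $p$, so they are equal.

\smallskip\noindent\emph{Step 4: conclusion.}
The linear spaces $\mathcal C_x$ define a saturated subsheaf $\mathcal D\subseteq T_F$ with $\mathcal D|_C=T_C^+$ for general $C$. The line bundle $\det(T_F/\mathcal D)$ has degree zero on $C$, so it is trivial. This gives a nonzero holomorphic $q$-form on $F$, and hence $q=0$.

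Therefore $-K_F\cdot C=\dim F+1$. By the choice of $d$, every rational curve meeting $F^\circ$ has at least this anticanonical degree. By \cite{CMSB02}, $F$ is a projective space. So $R_{\rho_0}$ is a polynomial ring, contrary to our assumption.
\end{proof}

\section{Proofs of Corollaries \ref{cor-fano} and \ref{cor-endo}}

\begin{proof}[Proof of Corollary \ref{cor-fano}]
Let $P=K_Y+(n+2)L$, and suppose that $-f^*K_X-(2n+3)P$ is nef. The bundle $\mathcal V=T_Y(P)$ is globally generated, and
\[\Omega_Y^{n-1}(-f^*K_X)=\omega_Y\otimes\mathcal V\otimes\det\mathcal V\otimes\cO_Y(-f^*K_X-(n+1)P+K_Y).\]
The last factor is ample. So this bundle has no $H^1$, by Griffiths' vanishing theorem. As in \cite{KT23}, the trace makes $T_X=\Omega_X^{n-1}(-K_X)$ a direct summand of its direct image. Hence $H^1(X,T_X)=0$.

Fano manifolds of dimension $n$ form a bounded family (\cite{KMM92}), so only finitely many of them satisfy $H^1(X,T_X)=0$. Applying Theorem \ref{main} with $H=-K_X$ to the non-toric ones gives $m(n)$.

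If $\rho(Y)=1$, then $m(n)P+f^*K_X$ is ample, and the degree bound follows. Finally, a toric manifold of Picard number $1$ is a projective space. So Conjecture \ref{conj} holds for Fano $X$, and the other cases were recalled in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-endo}]
Let $X$ be a rationally connected projective manifold with an int-amplified endomorphism $f$. By Yoshikawa \cite{Yos21}, $X$ is of Fano type. There are an ample $H$ and $a>1$ such that $f^*H-aH$ is ample. Then $(f^j)^*H-a^jH$ is ample for all $j\ge1$. So suitable iterates of $f$ satisfy $(*)$, and $X$ is toric by Theorem \ref{main}. In Picard number $1$, every surjective endomorphism of degree $>1$ is int-amplified.
\end{proof}

\end{document}
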